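\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\cT{{\mathcal T}}
\def\cH{{\mathcal H}}
\def\cC{{\mathcal C}}
\def\Mod{\operatorname{Mod}}
\def\Sp{\operatorname{Sp}}
\def\vol{\operatorname{vol}}

\begin{document}

\title[Mapping class groups and the line]{Mapping class groups of closed surfaces of large genus are not virtually left-orderable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite index subgroup of the mapping class group of a closed surface of large genus has no nontrivial action on the line by orientation preserving homeomorphisms. In particular it is not left-orderable, and its abelianization is finite.

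We use a Bochner formula to convert an action on the line into an equivariant holomorphic map from Teichm\"uller space to a Hilbert space. We then show that in large genus such a map is constant.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{BBF} projection complexes were used to make finite index subgroups of the mapping class group $\Mod(S)$ act on quasi-trees. In \cite{BBFS} the construction was sharpened, so that the order along standard paths is governed by exact identities and the actions can be made acylindrical. These groups therefore have many actions on spaces that are coarsely one-dimensional. Here we ask whether they can act on the line itself. If $S$ has boundary they can, since $\Mod(S)$ is then left-orderable \cite{RW}. If $S$ is closed, torsion prevents the whole group from acting, but the problem for finite index subgroups has remained open, see \cite[Section 6]{Farb}. A surjection onto $\Z$ gives an action on the line, so the problem includes Ivanov's question of whether these subgroups have finite abelianization \cite{Ivanov}.

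There are two difficulties. The first is that torsion, braid relations and lantern relations are all lost in a deep finite index subgroup. The second is that an action by homeomorphisms has no derivative and no evident linearization. In place of relations we use the complex structure of Teichm\"uller space, which is available for every subgroup and also provides the linearization.

\begin{thm}[Theorems \ref{holomorphic}, \ref{constant}]\label{main}
There exists $g_0$ so that the following holds. Let $S$ be a closed oriented surface of genus $g\ge g_0$ and let $\Gamma<\Mod(S)$ have finite index. Then every action of $\Gamma$ on $\R$ by orientation preserving homeomorphisms is trivial.
\end{thm}

\begin{cor}\label{corollary}
For $\Gamma$ as in Theorem \ref{main}:
\begin{enumerate}[(1)]
\item no nontrivial quotient of $\Gamma$ is left-orderable;
\item the abelianization of $\Gamma$ is finite;
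\item an orientation preserving action of $\Gamma$ on the circle has finite image if its Euler class vanishes in $H^2(\Gamma;\R)$.
\end{enumerate}
\end{cor}

For finite index subgroups of $\operatorname{SL}_n(\Z)$, $n\ge3$, the analogue of Theorem \ref{main} is due to Witte \cite{Witte}, and Deroin--Hurtado \cite{DH} treat general higher rank lattices. Earlier obstructions for finite index subgroups of $\Mod(S)$ need regularity. Baik--Kim--Koberda \cite{BKK} exclude faithful $C^2$ actions on compact one-manifolds, and Parwani \cite{Parwani} studies $C^1$ actions. Part (2) of the corollary answers Ivanov's question in large genus. It was known for subgroups containing the Torelli group \cite{Hain}, or a term of its lower central series when the genus is large compared to the depth \cite{EH}. See also \cite{PW,LL}. Our proof gives no value for $g_0$, and it leaves open the case of circle actions with nonzero real Euler class.

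In \cite{DKNP}, Deroin--Kleptsyn--Navas--Parwani use a stationary measure to put an action on the line in harmonic coordinates. In Section \ref{sec:harmonic} we adapt their construction to Teichm\"uller space. In Section \ref{sec:bochner} we show that the coordinates are pluriharmonic. This is modeled on the theorems of Siu and Sampson \cite{Siu,Sampson} and their extensions \cite{KS,JZ}. The usual argument fails because there is no invariant measure on the line, and we compensate by also integrating by parts along the line. The outcome, for $g\ge7$, is a nonconstant equivariant holomorphic map to a Hilbert space (Theorem \ref{holomorphic}).

In the last three sections we rule out such a map (Theorem \ref{constant}). We consider exponentially many copies of a genus $5$ subsurface. Holomorphicity gives a point of the Hilbert space that the standard generators of every copy move by a polynomial amount. Averaging over the copies then shows that the symplectic area of the map is exponentially small, and hence zero. The averaging is an instance of the multiplicativity of double cosets of Ismagilov and Olshanski, see \cite{Neretin}. Passing to a limit of affine actions as the rank grows is also used in \cite{FSS}.

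We use standard facts about mapping class groups and moduli of curves from \cite{FM,HM}. Projection complexes are not needed in the proofs.

\section{Dehn twists}
Throughout, $S$ is closed of genus $g\ge7$, $G=\Mod(S)$, and $\Gamma<G$ has finite index. Mapping classes fix the boundary pointwise, $T_c$ is the Dehn twist about $c$, and actions on one-manifolds preserve orientation. Recall that $\Mod(Y)$ is perfect if $Y$ is compact and connected of genus at least $3$.

The goal of this section is to bound the displacement of multitwists. This is what will control the cusps of moduli space. If $z$ is a fixed point free homeomorphism of an open interval, its centralizer acts on the quotient circle. It therefore carries a translation number $\tau$ with $\tau(z)=1$, which vanishes on elements that have a fixed point.

\begin{lemma}\label{commute}
If $H_1$ and $H_2$ commute with each other and with $z$, then $\tau$ is a homomorphism on at least one of them.
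\end{lemma}

\begin{proof}
The translation number is a homomorphism on any group that preserves a probability measure on the circle. If $H_1$ preserves none, it has a unique minimal set, and $H_2$ preserves this set. After collapsing the gaps, $H_1$ is minimal. An element of $H_2$ with a fixed point now fixes a dense orbit, so the image of $H_2$ acts freely. By H\"older's theorem this image is abelian, so it preserves a probability measure.
\end{proof}

The transfer argument in the next proof is in the spirit of \cite{Bridson,Putman}.

\begin{prop}\label{twists}
For every multicurve there are a finite set $Q\subset\Gamma$ and a constant $C$ so that the following holds. If $\Gamma$ acts on $\R$ and the elements of $Q$ move points by at most $D$, then every multitwist in $\Gamma$ about that multicurve moves points by at most $CD$.
\end{prop}

\begin{proof}
Fix a curve $c$ and a nontrivial power $z\in\Gamma$ of $T_c$. It suffices to find $Q$ so that each component $I$ of the complement of the fixed set of $z$ has length at most $D$. Put in $Q$ generators of the stabilizer $\Gamma_c$. If $I$ is longer than $D$, these generators cannot move $I$ off itself. So $\Gamma_c$ acts on $I$, and $\tau$ is defined on $\Gamma_c$.

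Suppose that $c$ is a boundary component of a subsurface $Y$ and that $\tau$ is a homomorphism on $\Gamma\cap\Mod(Y)$. Since $T_c$ is central in $\Mod(Y)$, the transfer $\Mod(Y)\to\R$ of $\tau$ is nonzero on $T_c$. Thus $Y$ has genus at most $2$.

Assume first that $c$ is nonseparating, or that both of its sides have genus at least $3$. Then $c$ lies in the boundary of two subsurfaces of genus at least $3$ with disjoint interiors. This contradicts Lemma \ref{commute}.

In the remaining case $c$ bounds a subsurface $Y$ of genus $1$ or $2$, and by Lemma \ref{commute} $\tau$ is a homomorphism on $\Gamma\cap\Mod(Y)$. Nonseparating twists generate $\Mod(Y)$, so the transfer is nonzero on such a twist. By the formula for the transfer, $\tau$ is nonzero on one of finitely many powers of nonseparating twists, taken from a list that does not depend on the action. That element has no fixed point in $I$. After enlarging $Q$ this contradicts the first case.
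\end{proof}

\section{Harmonic coordinates}\label{sec:harmonic}
Assume that $\Gamma$ is torsion-free. Let $\cT$ be the Teichm\"uller space of $S$, with a base point $x_0$, and let $X=\Gamma\backslash\cT$. Choose a smooth projective compactification $\bar X$ that maps to the Deligne--Mumford compactification and whose boundary has simple normal crossings.

Let $s_i$ be sections defining the boundary divisors, with sufficiently small norms, and let $\omega_0$ be a K\"ahler form on $\bar X$. We give $X$ the metric of Poincar\'e type
$$\omega=\omega_0-i\partial\bar\partial\beta,\qquad \beta=\sum_i\log(-\log|s_i|^2)\ge1.$$
It has the following properties. The first is standard \cite{CG,Kobayashi}, and the others are read off in local coordinates.
\begin{enumerate}[{\bf (M 1)}]
\item $\omega$ is complete and K\"ahler of finite volume, and its lift to $\cT$ has bounded geometry.
\item $\beta$ is proper, $\nabla\beta$ is bounded and all powers of $\beta$ are integrable. For some $\kappa>0$ we have $\Delta\beta\le-\kappa$ and $|\nabla\beta|\ge\kappa$ outside a compact set.
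\item Smooth functions on $\bar X$ have bounded gradient and Laplacian.
\end{enumerate}
Let $X_R=\{\beta\le R\}$ and let $\cT_R$ be its preimage in $\cT$. Fix $R_0$ so large that the interior of $X_{R_0}$ contains the compact set in (M 2) and the image of $x_0$. For $R\ge R_0$ the set $\cT_R$ is a connected manifold with boundary.

\begin{definition}
A \emph{harmonic coordinate} is an action of $\Gamma$ on $\R$ together with a function $h\colon\cT\times\R\to\R$, harmonic in the first variable and increasing in the second, so that $h(\gamma x,\gamma t)=h(x,t)$ and $h(x_0,t)=t$.
\end{definition}

The operators $\nabla,\Delta,d$ will always act on the variable $x$. For $s<t$ the function $h(\cdot,t)-h(\cdot,s)$ is positive and harmonic, so Harnack's inequality applies to it. It follows that each $h(x,\cdot)$ and each element of $\Gamma$ is bi-Lipschitz, and that all $x$-derivatives of $h$ are Lipschitz in $t$. For almost every $t$ the derivative
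$$\rho=\partial_th$$
is a positive harmonic function of $x$, and $|\nabla^k\rho|\le C_k\rho$. The density $\rho\,dt$ is $\Gamma$-invariant.

If $f(x,t)$ is $\Gamma$-invariant and $c\in\R$, let $[f](c)$ be the integral over $X$ of $f(x,t)$, where $t$ is determined by $h(x,t)=c$. Thus for a compactly supported $\psi$,
\begin{equation}\label{levels}
\int_X\int\psi(h)f\rho\,dt=\int\psi(c)[f](c)\,dc.
\end{equation}
We use the same notation on $X_R$. The following lemma says that the energy is distributed evenly along the line.

\begin{lemma}\label{flux}
Let $\Phi=[\,|\nabla h|^2]$. If $h$ is a harmonic coordinate with $|\nabla h|\le C\beta$, then $\Phi$ is constant.

If instead $h$ is an invariant function over $\cT_R$, with $\rho$ positive and harmonic, with $\Delta h$ equal to a constant $\delta$, and with vanishing normal derivative, then $\Phi'=2\delta\vol(X_R)$.
\end{lemma}

\begin{proof}
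Apply the divergence theorem to the invariant vector field $\int\psi(h)\rho\nabla h\,dt$. In the first case this is allowed because $X$ is complete and the field and its divergence are integrable. We get
$$\iint\psi'(h)\rho|\nabla h|^2+\psi(h)\nabla\rho\cdot\nabla h+\delta\psi(h)\rho=0,$$
with $\delta=0$ in the first case. Since $2\nabla\rho\cdot\nabla h=\partial_t|\nabla h|^2$, integration by parts in $t$ shows that the second term is $-\frac12$ times the first. Now use \eqref{levels}.
\end{proof}

\begin{prop}\label{exists}
If $\Gamma$ acts on $\R$ without a global fixed point, then there is a harmonic coordinate, possibly for a different action, with $|\nabla h|\le C\beta$ and $\Phi>0$.
\end{prop}

\begin{proof}
We first solve the Neumann problem on $\cT_R$, and then let $R\to\infty$.

\emph{Step 1: harmonic measures.} Since $\Gamma$ is finitely generated, some compact interval meets every orbit. Let $\varphi\ge0$ be continuous, compactly supported and positive on that interval. Let $u>0$ be the image of a fixed nonnegative bump function on $\cT_R$ under the Neumann resolvent $(\epsilon-\Delta)^{-1}$. For $t\in\R$ consider the equivariant family of finite measures
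$$\nu_x=\sum_{\gamma\in\Gamma}u(\gamma^{-1}x)\,\delta_{\gamma t},$$
rescaled so that $\nu_{x_0}(\varphi)=1$. Pair it with a compactly supported function. On any given compact set, the resulting function of $x$ is killed by $\epsilon-\Delta$ once $t$ is large. By Harnack's inequality and equivariance we may take a limit as $\epsilon\to0$ and $t\to\infty$. We get an equivariant family of nonzero, mutually comparable Radon measures $\nu_x$ that is Neumann harmonic in $x$.

Replace each atom of $\nu_{x_0}$ by an interval on which all the $\nu_x$ are uniform, and let $\Gamma$ act affinely between these intervals. Then collapse the intervals of measure zero. This gives an action on an open interval $J$, still without a global fixed point, on which $\nu_{x_0}$ is Lebesgue measure.

\emph{Step 2: primitives.} Suppose that $J$ has a finite endpoint, say the left one, and put $h(x,t)=\nu_x(\inf J,t]$. The total mass of $\nu_x$ is either infinite or harmonic on $X_R$, so the range of $h(x,\cdot)$ does not depend on $x$. By Lemma \ref{flux}, $\Phi$ is constant. Since $|\nabla h|\le Ch$, this constant is $0$. Then $h$ does not depend on $x$ and $\Gamma$ acts trivially, a contradiction. So $J=\R$.

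Using a partition of unity, choose primitives $h(x,\cdot)$ of the $\nu_x$ that are invariant and smooth in $x$. The Laplacian and the normal derivative of $h$ do not depend on $t$, so they descend to $X_R$. After adding a function on $X_R$, the normal derivative vanishes and $\Delta h$ is a constant $\delta$. By Lemma \ref{flux}, $\Phi$ is an affine function on $\R$. It is nonnegative, so $\delta=0$ and $\Phi$ is constant. Translate $t$ so that $h(x_0,t)=t$.

\emph{Step 3: $\nabla h$ is bounded.} In this step constants may depend on $R$. Let $A(t)$ be the maximum of $|\nabla h(\cdot,t)|$ on a compact connected domain. We take this domain to contain a fundamental domain, the point $x_0$, and the translates of $x_0$ by a symmetric generating set. The function $A$ is Lipschitz, and generators move $t$ by at most $CA(t)$. Hence $A(\gamma t)\le C_\gamma A(t)$ for all $\gamma$. On a slightly larger domain $U$ we therefore have $|\nabla h(\cdot,t)|\le CA(t)$. Elliptic estimates give $\int_U|\nabla h(\cdot,t)|^2\ge A(t)^2/C$.

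Fix $t_1$ and let $I$ be the interval of length $A(t_1)/C$ around it, on which $A$ is comparable to $A(t_1)$. The range of $h$ on $U\times I$ has length at most $CA(t_1)$. So by \eqref{levels},
$$A(t_1)^3/C\le\int_U\int_I\rho|\nabla h|^2\le CA(t_1)\Phi.$$
Thus $A$ is bounded, and so is $\nabla h$. The action is nontrivial, so we can rescale $h$ and $t$ to make the supremum of $|\nabla h|$ on $\cT_{R_0}\times\R$ equal to $1$.

\emph{Step 4: the cusps.} From now on constants do not depend on $R$. Every element of $\Gamma$ now has bounded displacement, so Proposition \ref{twists} applies.

Cover $\bar X$ by finitely many small semialgebraic polydiscs and fix a smooth partition of unity subordinate to them. Lift these to a cover of $\cT$ by connected sets $U$ with functions $\chi_U$. The stabilizer of each $U$ is virtually a group of multitwists about one multicurve, and there are finitely many orbits of intersecting pairs $(U,U')$.

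Choose points $q_U\in U$ lying in finitely many $\Gamma$-orbits, and put
$$h^0(x,t)=\sum_U\chi_U(x)h(q_U,t).$$
We have $h(zq,t)=h(q,z^{-1}t)$. So by Proposition \ref{twists}, moving $q_U$ by the stabilizer of $U$ changes $h(q_U,t)$ by a bounded amount. It follows that $h(q_U,t)-h(q_{U'},t)$ is bounded when $U$ meets $U'$, and that $h-h^0$ is bounded on $\cT_{R_0}$. By (M 3), $\nabla h^0$ and $\Delta h^0$ are bounded.

Fix $t$ and let $w=\pm(h-h^0)-C'\beta$ with $C'$ large. Then $w\le0$ on $\cT_{R_0}$. By (M 2), $w$ is subharmonic on $\cT_R\smallsetminus\cT_{R_0}$ and has negative outward derivative on $\partial\cT_R$. By Step 3 it is bounded. Reflected Brownian motion reaches $\cT_{R_0}$ almost surely, because $X_R$ is compact. Therefore $w\le0$ everywhere, that is $|h-h^0|\le C'\beta$. By (M 1), we get $|\nabla h|\le C\beta$ at distance at least $1$ from $\partial\cT_R$.

Finally, translate $h$ and $t$ so that $|\nabla h(\cdot,0)|\ge\frac12$ somewhere in a fixed compact fundamental domain for $\cT_{R_0}$. Pass to a convergent subsequence as $R\to\infty$. The actions converge as well, since $\gamma t=h(\gamma^{-1}x_0,t)$. The limit is a harmonic coordinate with $\nabla h\not\equiv0$, so the constant $\Phi$ is positive.
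\end{proof}

\section{A Bochner formula}\label{sec:bochner}
The following proposition is the key to the first half of the paper.

\begin{prop}\label{pluri}
A harmonic coordinate with $|\nabla h|\le C\beta$ is pluriharmonic in $x$.
\end{prop}

\begin{proof}
Let $N=\dim_{\mathbb C}X$ and $\Xi=dd^ch\wedge\omega^{N-2}$. Let $\psi$ be smooth and compactly supported, and write $\psi,\psi'$ for $\psi(h),\psi'(h)$. Integrating over $t$ and over $X$, put
\begin{align*}
A&=\iint\psi\rho\,dd^ch\wedge\Xi,&
B&=\iint\psi\,d\rho\wedge d^ch\wedge\Xi,\\
E&=\iint\psi'\rho\,dh\wedge d^ch\wedge\Xi,&
B'&=\iint\psi\,dh\wedge d^ch\wedge dd^c\rho\wedge\omega^{N-2}.
\end{align*}
Note that $d\rho\wedge d^ch\wedge\Xi=dh\wedge d^c\rho\wedge\Xi$, since $\Xi$ has type $(N-1,N-1)$.

The two forms
$$\int\psi\rho\,d^ch\wedge\Xi\,dt\qquad\text{and}\qquad\int\psi\,dh\wedge d^ch\wedge d^c\rho\wedge\omega^{N-2}\,dt$$
are $\Gamma$-invariant, because they are linear in $\rho\,dt$. They and their differentials are bounded by powers of $\beta$, so Stokes' theorem applies to them. The first gives $A+B+E=0$ and the second gives $B'=B$. Integrating $\partial_t(\psi\,dh\wedge d^ch\wedge\Xi)$ over $t$ gives $E+2B+B'=0$. Hence $A=-\frac23E$.

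Since $h$ is harmonic, $dd^ch$ is a primitive $(1,1)$-form. So $dd^ch\wedge\Xi$ is a negative constant times $|dd^ch|^2\vol$. Define
$$\alpha=[\,dd^ch\wedge\Xi/\vol],\qquad \varepsilon=[\,dh\wedge d^ch\wedge\Xi/\vol].$$
By \eqref{levels}, the identity $A=-\frac23E$ for all $\psi$ says that $\alpha=\frac23\varepsilon'$. As $|\nabla h|^4$ is bounded by an integrable function, Cauchy--Schwarz gives $\varepsilon^2\le-C\alpha$. Thus $\varepsilon'\le-\varepsilon^2/C$ on all of $\R$. A nonzero solution of this inequality blows up in finite forward or backward time. Therefore $\varepsilon=0$, so $\alpha=0$, and $dd^ch=0$.
\end{proof}

\begin{definition}
An \emph{admissible map} is a holomorphic map $F\colon\cT\to\cH$ to a complex Hilbert space that is Lipschitz for the Teichm\"uller metric and equivariant for an action of $G$ by complex affine isometries.
\end{definition}

\begin{thm}\label{holomorphic}
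Let $g\ge7$. If a finite index subgroup of $G$ acts nontrivially on $\R$, then there is a nonconstant admissible map.
\end{thm}

\begin{proof}
Finite groups act trivially on $\R$, so we may assume that the subgroup $\Gamma$ is torsion-free. Restricting to an interval, we may assume that there is no global fixed point. Let $h$ be given by Proposition \ref{exists}. It suffices to construct a $\Gamma$-equivariant map, since the sum of its finitely many translates is equivariant for the induced action of $G$.

By Proposition \ref{pluri}, for almost every $t$ we have $\rho(\cdot,t)=\operatorname{Re}W_t$, where $W_t$ is a holomorphic map from $\cT$ to the right half-plane with $W_t(x_0)=1$. Define holomorphic maps
$$F_T\colon\cT\to L^2\Big([-T,T]\times\R_+,\frac{dt\,ds}{2T}\Big),\qquad F_T(x)(t,s)=\frac{e^{-sW_t(x)}-e^{-s}}{s}.$$
For tangent vectors $v$ at $x$ and $v'$ at $x'$ we have
\begin{equation}\label{kernel}
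\langle dF_T(v),dF_T(v')\rangle=\frac1{2T}\int_{-T}^T\frac{dW_t(v)\,\overline{dW_t(v')}}{W_t(x)+\overline{W_t(x')}}\,dt.
\end{equation}
Let $F$ be an ultralimit of the $F_T$ as $T\to\infty$. The Schwarz lemma on Teichm\"uller discs gives $|dW_t(v)|\le C\rho\|v\|$. The averages of $\rho(x,\cdot)$ tend to $1$, because $h(x,t)-t$ is bounded. So $F$ is holomorphic and Lipschitz.

For $\gamma\in\Gamma$, the function $\gamma'(t)W_{\gamma t}(\gamma x)-W_t(x)$ is imaginary and does not depend on $x$. So the integrand of \eqref{kernel} is an invariant density. It is bounded in $t$, and $\gamma$ has bounded displacement, so the limit of \eqref{kernel} is $\Gamma$-invariant. Hence $\Gamma$ acts by complex affine isometries on the closed affine span of $F(\cT)$, and $F$ is equivariant. We are done unless $F$ is constant.

If $F$ is constant, the averages of $|\nabla\rho(x,\cdot)|^2$ tend to $0$ along the ultrafilter for each $x$. We can then choose $t_j$ so that $h(x,t+t_j)-t_j$ converges to a harmonic coordinate of the form $t+f(x)$. It has the same $\Phi>0$ by dominated convergence. So $f$ is a nonconstant pluriharmonic function, equivariant for an action by translations. We now take for $F$ a holomorphic function with real part $f$, and it remains to see that it is Lipschitz.

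By Proposition \ref{twists} multitwists translate trivially, so $F$ is single valued near each boundary point of $\bar X$. The bound $|dF|\le C\beta$ excludes poles, so $F$ is bounded there. By compactness of the Deligne--Mumford space, $F$ then has bounded oscillation on Teichm\"uller balls of some fixed radius. The Schwarz lemma finishes the proof.
\end{proof}

\begin{remark}
If $X$ is any compact K\"ahler manifold of complex dimension at least $2$, the same argument works with no discussion of cusps. The resulting affine action has no fixed point, by the maximum principle. So a K\"ahler group with property (T) has no nontrivial action on the line.
\end{remark}

\section{Areas}
For the rest of the paper $F$ is an admissible map and $\Omega$ is the K\"ahler form of $\cH$. The \emph{area} of a holomorphic curve in moduli space is the integral of $F^*\Omega$ over it, that is, the integral of $\|F'\|^2$. In this section we show that the areas we need are determined by two numbers. Constants in $O(\cdot)$ may depend on $F$ and $g$. They disappear in the limits.

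\subsection{Lifts of twists}
Consider the principal $\R$-bundle over $\cH$ with a connection of curvature $\Omega$. Its connection preserving automorphisms that cover elements of $G$ form a central extension $\R\to\tilde G\to G$. For $f\in G$ and $x\in\cH$, let $f_x$ be the lift of $f$ that agrees over $x$ with parallel transport along the segment $[x,fx]$. The difference $f_x-f_{x'}$ is the symplectic area of a quadrilateral. So if $f$ moves both $x$ and $x'$ by at most $\epsilon$, then
\begin{equation}\label{quadrilateral}
|f_x-f_{x'}|\le C\epsilon\,(\epsilon+\|x-x'\|).
\end{equation}

Let $z$ be a multitwist, and suppose that $p\in\cT$ has disjoint annuli of modulus at least $y\ge1$ around the curves of $z$. Repeatedly doubling these moduli gives points $p=p_0,p_1,\dots$ with $d(p_j,p_{j+1})=O(1)$ and $d(p_j,zp_j)=O(2^{-j}/y)$. By \eqref{quadrilateral}, the lifts $z_{F(p_j)}$ converge to a lift $\tilde z$, and
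\begin{equation}\label{lift}
z_{F(p)}-\tilde z=O(1/y).
\end{equation}
The $j$th terms of two such sequences are at distance $O(j)$, so $\tilde z$ does not depend on $p$. The assignment $z\mapsto\tilde z$ commutes with conjugation and is a homomorphism on the multitwists about any fixed multicurve.

By Harer's theorem \cite{Harer}, $H^2(G;\R)$ is spanned by the class of the universal cover of $\Sp(2g,\R)$, and this class is nonzero on the mapping class group of a subsurface of genus $5$. So $\tilde G$ is obtained from the universal cover by pulling back to $G$ and sending the generator of $\pi_1\Sp(2g,\R)$ to a number $a\in\R$. A multitwist $z$ has a second lift $z^\flat$, found by following its unipotent one-parameter subgroup. All nonseparating twists $T$ are conjugate, so for them $\tilde T=T^\flat-b$ with a fixed $b\in\R$.

Now consider a relation $\prod[f_i,f_i']\prod z_j=1$, where the $z_j$ are multitwists about nonseparating curves with total exponent $e$. Using the lifts $z_j^\flat$, the relation evaluates to an integer $\Lambda\in\pi_1\Sp(2g,\R)$. Using the lifts $\tilde z_j$, it evaluates to
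\begin{equation}\label{relation}
a\Lambda-be.
\end{equation}

Suppose that the relation is the monodromy of a holomorphic family of curves whose degenerations have only nonseparating nodes. Apply Stokes' theorem to a fundamental polygon for the base with its cusps truncated, and use \eqref{lift}. With the appropriate choice of signs, we find that \eqref{relation} is the area of the family. Here $e$ is the number of nodes and $\Lambda$ is the degree of the Hodge bundle.

In genus at least $4$, both the Satake boundary and the locus of curves with automorphisms have codimension at least $2$. So a general complete intersection curve in the Satake compactification carries a complete family of smooth curves \cite{HM}. By the Lefschetz theorem \cite{GM}, the monodromy of this family is the whole mapping class group.

\begin{lemma}\label{ab}
If $F$ is nonconstant then $a>0$ and $b\le a/8$.
\end{lemma}

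\begin{proof}
The complete families just described pass through a general point in a general direction. So one of them has positive area $a\Lambda$, with $\Lambda>0$. A general pencil of curves of bidegree $(2,g+1)$ in $\P^1\times\P^1$ has $\Lambda=g$ and has $8g+4$ nodes, all nonseparating \cite{HM}. Its area $ga-(8g+4)b$ is nonnegative.
\end{proof}

\subsection{Pinching}
Let $\Sigma\subset S$ be a subsurface of genus $5$ with $n\ge3$ boundary components and connected complement. Let $\cT_{5,n}$ be the Teichm\"uller space of genus $5$ with $n$ marked points.

Choose holomorphically varying local coordinates at the marked points, for instance by using the Bers fiber space. Also fix a pointed Riemann surface, with local coordinates, representing the complement of $\Sigma$. Plumbing the two with necks of modulus about $y$ gives holomorphic maps $\iota_y$ to $\cT$. Each is defined on a part of $\cT_{5,n}$, and these parts exhaust $\cT_{5,n}$ as $y\to\infty$.

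Changing the local coordinates, or twisting a bounded amount in the necks, moves $\iota_y$ by $O(1/y)$ on compact sets. So $\iota_y$ is $\Mod(\Sigma)$-equivariant up to $O(1/y)$. Therefore a pointed ultralimit of the maps $F\circ\iota_y$ is a holomorphic map
$$F_\infty\colon\cT_{5,n}\to\cH_\infty$$
to an ultrapower of $\cH$, and it is exactly $\Mod(\Sigma)$-equivariant.

\begin{lemma}\label{pinched}
Consider a complete family of smooth genus $5$ curves over a Riemann surface, with $n$ distinct sections, no three of which meet. Let $\Lambda$ be the degree of its Hodge bundle, let $K_i$ be the degree of the relative cotangent bundle on the $i$th section, and let $\delta$ be the total intersection number of the pairs of distinct sections. Then its area with respect to $F_\infty$ is
$$a\Lambda+b\Big(\delta+\sum_iK_i\Big).$$
\end{lemma}

\begin{proof}
Remove from the base the points where sections collide, together with one more point. Trivialize the relative tangent bundle along each section away from that extra point. This lifts the monodromy to $\Mod(\Sigma)$.

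Let $T_i$ be the $i$th boundary twist. A simple collision of sections $i$ and $j$ contributes $T_{ij}T_i^{-1}T_j^{-1}$, where $T_{ij}$ is the twist about a curve enclosing those two boundary components. The extra point contributes $\prod T_i^{-K_i}$. All of these curves are nonseparating in $S$, and the total exponent is $e=-\delta-\sum K_i$.

The image of $\Mod(\Sigma)$ in $\Sp(2g,\R)$ lies in a semidirect product of $\Sp(10,\R)$ with a unipotent group, and the unipotent group contains the images of these twists. So the integer attached to the monodromy relation is the degree $\Lambda$ of the genus $5$ Hodge bundle. Apply Stokes' theorem to $F\circ\iota_y$ on a truncated polygon. Let $y\to\infty$, and then remove the truncation. The estimate \eqref{lift} is uniform in $p$, so the limit is \eqref{relation}.
\end{proof}

Apply this to one marked point moving on a fixed curve while the others stay put. The area is $b(n+7)$, so $b\ge0$. Together with Lemma \ref{ab} this gives, for nonconstant $F$,
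\begin{equation}\label{bbound}
0\le b\le a/8.
\end{equation}

\section{Base points}\label{sec:base}
Fix a closed surface $C_0$ of genus $5$, and let $Y\subset C_0$ be the complement of an open disc. We view $Y$ as a central disc with ten bands, whose core curves $c_1,\dots,c_{10}$ form a chain. The central disc together with bands $1$ and $3$ is a pair of pants, bounded by curves isotopic to $c_1$ and $c_3$ and by a third curve $c_0$. The twists about $c_0,\dots,c_{10}$ are the Humphries generators of $\Mod(Y)$ \cite{FM}. Let $J(c)$ be the set of bands used by $c$, so that $J(c_0)=\{1,3\}$ and $J(c_p)=\{p\}$ for $p\ge1$.

Given $m\ge2$, draw $m$ evenly spaced parallel arcs across each band, each extending a fixed distance beyond both sides of the band. An element $k\in\{0,1\}^{10m}$ selects one endpoint of each arc. Together with one more fixed point outside $Y$, these endpoints form a configuration $z_k$ of $n=10m+1$ points. We write $k_p\in\{0,1\}^m$ for the part of $k$ that belongs to band $p$.

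Let $\Sigma$ be $C_0$ minus small discs around the points of $z_0$. Dragging $z_k$ to $z_0$ along the arcs carries $Y$ to an embedding
$$e_k\colon Y\to\Sigma.$$
It is obtained from the inclusion by pushing a finger of the band around each hole selected by $k$. For $g$ large, embed $\Sigma$ in $S$ with connected complement.

The following proposition is where we use that $F$ is holomorphic. The point is that the bound is polynomial in $m$ and does not depend on $g$.

\begin{prop}\label{polynomial}
There is an absolute constant $L$ so that the following holds. If $F$ is nonconstant then there is $x\in\cH$ with
$$\|T_{e_k(c_p)}x-x\|\le m^L\sqrt a$$
for all $k$ and all $p=0,\dots,10$.
\end{prop}

\begin{proof}
Rescale so that $a=1$. In this proof \emph{polynomial} means bounded by a fixed power of $m$. It suffices to find a convex combination of points of $F_\infty(\cT_{5,n})$ with polynomial displacement. Indeed, the same combination for $F\circ\iota_y$ then works for a suitable $y$.

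Fix once and for all a complete family $\cC\to B$ of smooth genus $5$ curves with full monodromy, a projective embedding of $\cC$, and a smooth trivialization $\tilde B\times C_0$ over the universal cover. A point $u\in\tilde B$ and a point $\tilde z$ in the universal cover of the configuration space of $C_0$ determine a point $(u,\tilde z)\in\cT_{5,n}$. The points $u$ that we use will stay in a fixed compact set.

\emph{Step 1: moving the marked points.} By Lemma \ref{pinched} and \eqref{bbound}, moving one point over a whole fiber sweeps out area at most $Cn$. So by the mean value inequality, at an $r$-separated configuration the derivative of $F_\infty$ in each marked point is at most $C\sqrt n/r$.

Call a path of configurations \emph{controlled} if its length and the inverse of its separation are polynomial. Then $F_\infty$ changes by a polynomial amount along a controlled path in a fixed fiber. Any two configurations with polynomial inverse separation are joined by a controlled path. To see this, choose a third configuration separated from both, and move the points one at a time, detouring around the others.

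\emph{Step 2: moving the curve.} Let $\theta$ be the Fubini--Study form on $\cC$ and let $D$ be the degree of a fiber. Let $Z$ be the $n$-fold fiber power of $\cC$ over $B$, with projections $\pi_i$ to $\cC$.

For general hyperplane sections $H_1,\dots,H_n$, the curve $\bigcap\pi_i^{-1}(H_i)\subset Z$ has degree $D^n$ over $B$. Lemma \ref{pinched} applies to the components of its normalization. Summing over the components, we have
$$\Lambda=D^n\Lambda(B),\qquad K_i=D^{n-1}(K_{\cC/B}\cdot H_i),\qquad\delta=\tbinom n2D^{n-2}(H_1\cdot H_2).$$
So its area is at most $Cn^2D^n$. Averaging over the hyperplanes by Crofton's formula gives
\begin{equation}\label{crofton}
\int_ZF_\infty^*\Omega\wedge\pi_1^*\theta\wedge\dots\wedge\pi_n^*\theta\le Cn^2D^n.
\end{equation}

The $\theta$-orthogonal complements of the fibers form a connection on $\cC\to B$, and its holonomy preserves the area on the fibers. We use it to transport all $n$ points at once. Write $\theta$ as the sum of its vertical and horizontal parts and expand \eqref{crofton}. Every term is nonnegative, so we may keep only the term in which all $n$ factors are vertical. We conclude that the horizontal derivative of $F_\infty$ has mean square at most $Cn^2$. Here the mean is over $u\in B$ and over $n$ independent points of the fiber, distributed according to area.

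\emph{Step 3: combining the two.} Give $B$ its hyperbolic metric, and fix a disc $U\subset\tilde B$ and an element $\gamma\in\pi_1(B)$. Choose $u\in U$ and $u'\in\gamma U$ at random. The point at any given fraction of the geodesic $[u,u']$ has bounded density. So by Step 2, the horizontal lift of $[u,u']$ starting at a random configuration $z$ has image under $F_\infty$ of expected length at most $Cn$.

With probability at least $\frac12$ the configuration $z$ is $\frac1{Cn}$-separated, and we condition on this event. In our trivialization the holonomy along $[u,u']$ is an isotopy of $C_0$ from a fixed compact family. So it moves $z$ along a controlled path.

Fix a lift $\tilde z_0$ of $z_0$. We now go from $(u,\tilde z_0)$ to $(u',\tilde z_0)$ as follows. Move $z_0$ to $z$ by a controlled path and follow the horizontal lift. Then, in the fiber over $u'$, undo the two controlled paths. By Step 1,
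\begin{equation}\label{mean}
\E\,\|F_\infty(u,\tilde z_0)-F_\infty(u',\tilde z_0)\|\quad\text{is polynomial.}
\end{equation}

Let $x$ be the mean of $F_\infty(u,\tilde z_0)$ over $u\in U$. Given $p$, choose $\gamma$ with monodromy $T_{c_p}$. Given $k$, let $\tilde z_k$ be reached from $\tilde z_0$ by moving along the arcs, which is a controlled path. At $\tilde z_k$ the class $T_{e_k(c_p)}$ is represented by one fixed diffeomorphism of $C_0$, a twist about $c_p$ supported in $Y$. Hence
$$T_{e_k(c_p)}(u,\tilde z_k)=(\gamma u,\tilde z'),$$
where $\tilde z'$ is obtained from $\tilde z_k$ by an isotopy from a compact family that does not depend on $k$ or $m$. So $T_{e_k(c_p)}F_\infty(u,\tilde z_0)$ is at polynomial distance from $F_\infty(\gamma u,\tilde z_0)$. Average over $u$ and apply \eqref{mean}.
\end{proof}

\section{Finger moves}
We now let the genus tend to infinity with $m$ fixed. Enlarge the extra hole of $\Sigma$ until it touches the central disc of $Y$ along an interval $I$. Choose $I$ on the boundary component isotopic to $c_1$ of the pair of pants from Section \ref{sec:base}. Attach a connected surface to all of $\partial\Sigma$ except $I$, so as to get a surface $S_0$ with one boundary component.

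Let $S_{j+1}$ be a boundary connected sum of $S_j$ with a one-holed torus, taken away from $I$. Put $S_\infty=\bigcup S_j$ and $G_\infty=\bigcup\Mod(S_j)$. The closure $R$ of $S_\infty\smallsetminus Y$ is an infinite boundary connected sum of one-holed tori, and it meets $Y$ in one interval. Let $K<G_\infty$ be its compactly supported mapping class group.

Fix a unitary representation of $G_\infty$. Let $V$ be the space of $K$-invariant vectors and let $P$ be the orthogonal projection onto $V$. If an embedding $e\colon Y\to S_\infty$ extends to $w\in G_\infty$ and $v\in V$, then $v_e=wv$ depends only on $e$ and $v$.

\subsection{Projections}
A \emph{finger} is a simple closed curve in $R$ together with an arc in $R$ joining it to a side of a band. A \emph{system} is a finite set of disjoint fingers whose curves together do not separate $R$. Pushing the bands around the fingers of a system $\tau$ gives an embedding of $Y$, which extends to some $w_\tau\in G_\infty$. We write $v_\tau=w_\tau v$. By the classification of surfaces, two systems with the same attaching points differ by an element of $K$.

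The following lemma says that, after projecting to $V$, all that matters is which bands have fingers.

\begin{lemma}\label{projections}
There are commuting orthogonal projections $\Pi_1,\dots,\Pi_{10}$ of $V$ so that for every system $\tau$ we have $Pv_\tau=\big(\prod_p\Pi_p\big)v$. The product is over the bands on which $\tau$ has a finger.
\end{lemma}

\begin{proof}
Fix a side of a band. For a single finger $\sigma$ on that side put $\Pi v=Pv_\sigma$. This does not depend on $\sigma$. We claim that if $\sigma_1,\dots,\sigma_M$ form a system on that side, then
\begin{equation}\label{average}
\Big\|\frac1M\sum_iv_{\sigma_i}-\Pi v\Big\|^2\le\frac{\|v\|^2}M.
\end{equation}

The real part of $\langle v_{\sigma_i},v_{\sigma_j}\rangle$, $i\ne j$, is a number $\kappa$ that depends only on $v$ and the side. So it suffices to show that $\kappa=\|\Pi v\|^2$. Take $\sigma_i$ to run along a collar of $\partial R$ to a curve in the $i$th torus. The averages of the $v_{\sigma_i}$ converge to a vector of squared norm $\kappa$. Each element of $K$ fixes all but finitely many $\sigma_i$, so this vector lies in $V$. It therefore equals $\Pi v$, which proves \eqref{average}.

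Now let $\tau=\tau'\cup\{\sigma\}$. Choose fingers $\sigma_1,\dots,\sigma_M$, attached next to the attaching point of $\sigma$, that form a system together with $\tau'$. The fingers $\sigma_i'=w_{\tau'}^{-1}(\sigma_i)$ form a system, and
$$Pv_\tau=Pv_{\tau'\cup\{\sigma_i\}}=Pw_{\tau'}v_{\sigma_i'}$$
for each $i$. Average over $i$ and let $M\to\infty$. By \eqref{average}, $Pv_\tau=Pw_{\tau'}\Pi v$. By induction, $v\mapsto Pv_\tau$ is the product of the operators of the individual fingers, taken in any order.

Two adjacent fingers on the same side give the same embedding as one finger around the band sum of their curves. So $\Pi^2=\Pi$, and an idempotent contraction is an orthogonal projection. The inverse of a finger move is a finger move on the other side of the band. So the operator for the other side is $\Pi^*=\Pi$.
\end{proof}

Next we show that averaging over the embeddings $e_k$ carries out these projections with exponential accuracy. Write $v_k=v_{e_k}$.

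\begin{cor}\label{mixing}
Let $J$ be a set of bands, let $v\in V$ and let $u=\big(\prod_{p\notin J}\Pi_p\big)v$. Fix $k_p$ for $p\in J$, and let $\E$ denote the average over the remaining coordinates of $k$. Then
$$\|\E v_k-\E u_k\|\le10\cdot2^{-m/2}\|v\|.$$
\end{cor}

\begin{proof}
First let $k$ be supported on the single band $p$. For $k\ne k'$, the embedding $e_k$ is obtained from $e_{k'}$ by a nonempty system of fingers on that band. So Lemma \ref{projections} gives $\langle v_k,v_{k'}\rangle=\|\Pi_pv\|^2$. If $\Pi_pv=v$, it follows that all the $v_k$ equal $v$. If $\Pi_pv=0$, they are $2^m$ orthogonal vectors. Hence their average is within $2^{-m/2}\|v\|$ of $\Pi_pv$.

Now fix arbitrary coordinates on the other bands. There is one element of $G_\infty$ that creates the corresponding fingers and is the identity near the arcs across band $p$. So the same estimate holds with those coordinates fixed. Apply it to each $p\notin J$ in turn.
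\end{proof}

We will use the following standard fact. Let $R''$ be obtained by attaching a $1$-handle to a compact connected surface $R'$ of genus at least $2$. Let $\zeta$ be a curve that runs once over the handle and meets $R'$ in a nonseparating arc. Then $\Mod(R'')$ is generated by $\Mod(R')$ and $T_\zeta$. This follows from the Birman exact sequence if the handle splits a boundary component, and from the Lickorish generators if it joins two, see \cite[Chapter 4]{FM}.

\begin{lemma}\label{perfect}
Let $c$ be one of $c_0,\dots,c_{10}$, and suppose that $u\in V$ is fixed by $\Pi_p$ for all $p\notin J(c)$. Then $T_c$ lies in a perfect subgroup of $\Mod(Y)$ that fixes $u$.
\end{lemma}

\begin{proof}
Let $p\notin J(c)$. Close up an arc across band $p$ along $\partial Y\smallsetminus I$ to get a curve $\alpha\subset Y$. Let $\zeta$ be the band sum of $\alpha$ with the curve of a finger on band $p$. The finger move is realized by $(T_\zeta T_\alpha^{-1})^{\pm1}$. It fixes $u$, since $\Pi_pu=u$ and $P$ is an orthogonal projection. So $T_\zeta u=T_\alpha u$.

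Choose a curve $\eta\subset R$ meeting $\zeta$ once. Then $T_\eta$ fixes $u$, and $T_\alpha$ commutes with both $T_\eta$ and $T_\zeta$. By the braid relation,
$$T_\alpha^2u=T_\zeta T_\eta T_\zeta u=T_\eta T_\zeta T_\eta u=T_\alpha u.$$
Hence $T_\alpha$ and $T_\zeta$ fix $u$.

Attach to $R$ a $1$-handle along an arc across each band $p\notin J(c)$. By the fact above, $u$ is fixed by the compactly supported mapping class group of the resulting surface. Up to isotopy, this surface contains the subsurface $Y'\subset Y$ formed by those handles and a collar of $\partial Y\smallsetminus I$. The surface $Y'$ is connected, and it is obtained from $Y$ by removing at most two $1$-handles. So it has genus at least $3$, and $\Mod(Y')$ is perfect.

Finally, $c$ is isotopic to a boundary component of the union of the central disc with the bands in $J(c)$. By our choice of $I$, we can take a component that does not contain $I$. Therefore $c$ is isotopic into $Y'$.
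\end{proof}

\subsection{Conclusion}

\begin{thm}\label{constant}
If $g$ is sufficiently large, every admissible map is constant.
\end{thm}

\begin{proof}
By Harer's theorem we can fix a relation $\prod[f_i,f_i']=1$ in $\Mod(Y)$ with $\Lambda\ne0$, written as a word in the Humphries generators. A cocycle $\xi$ of $\Mod(Y)$ with values in a unitary representation maps this word to a closed polygon. Let $q(\xi)$ be the symplectic area of the polygon divided by $\Lambda$. Then $q$ is continuous in the values of $\xi$, and
\begin{equation}\label{quadratic}
|q(\xi)|\le C\max_p\|\xi(T_{c_p})\|^2
\end{equation}
for an absolute constant $C$. Given an admissible map and any point $x\in\cH$, the cocycle $\xi_x(f)=fx-x$ satisfies $q(\xi_x)=a$ by \eqref{relation}.

Suppose that nonconstant admissible maps exist for arbitrarily large $g$, and rescale them so that $a=1$. Fix $m$. For each such $g$ that is large enough, embed $S_j$ in $S$, with $j\to\infty$ as $g\to\infty$. Let $x$ be the point given by Proposition \ref{polynomial}. Choose $w_k\in G_\infty$ extending $e_k$. Consider the points $w_k^{-1}x$ and their average $x_*$.

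The cocycles on $\Mod(Y)$ of these points are bounded independently of $g$. So they have ultralimits $\xi_k$ and $\xi_*=\E\xi_k$, with values in the ultraproduct of the linear representations. This ultraproduct is a unitary representation of $G_\infty$.

Let $A$ be a finite convex combination of elements of $K$. Since $K$ commutes with $\Mod(Y)$, the cocycle of the point $Ax_*$ is $A\xi_{x_*}$. Hence $q(A\xi_*)=1$. By the mean ergodic theorem $P$ is a strong limit of such $A$, and so
\begin{equation}\label{one}
q(P\xi_*)=1.
\end{equation}

Let $c$ be one of $c_0,\dots,c_{10}$. The vector $d_k=w_k\xi_k(T_c)$ is the ultralimit of $T_{e_k(c)}x-x$. So it has norm at most $m^L$, and it depends only on the $k_p$ with $p\in J(c)$. Let $v\in V$ be a unit vector and let $u=\big(\prod_{p\notin J(c)}\Pi_p\big)v$. By Corollary \ref{mixing},
$$|\langle\xi_*(T_c),v-u\rangle|=|\E\langle d_k,v_k-u_k\rangle|\le10\,m^L2^{-m/2}.$$
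The function $f\mapsto\langle\xi_*(f),u\rangle$ is a homomorphism on the stabilizer of $u$ in $\Mod(Y)$. By Lemma \ref{perfect} it vanishes on $T_c$. Therefore
$$\|P\xi_*(T_c)\|\le10\,m^L2^{-m/2}.$$
For $m$ large this contradicts \eqref{quadratic} and \eqref{one}.
\end{proof}

Theorems \ref{holomorphic} and \ref{constant} complete the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{corollary}]
A countable left-orderable group acts faithfully on $\R$, which gives (1). Part (2) follows from (1), because $\Gamma$ is finitely generated. In (3) the integral Euler class is torsion, so it vanishes on a finite index subgroup. The action of that subgroup lifts to $\R$, where it is trivial by Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{DKNP13}

\bibitem[BKK19]{BKK} H. Baik, S. Kim and T. Koberda, \emph{Unsmoothable group actions on compact one-manifolds}, J. Eur. Math. Soc. 21 (2019).

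\bibitem[BBF15]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem[BBFS19]{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019).

\bibitem[Bri10]{Bridson} M. Bridson, \emph{Semisimple actions of mapping class groups on CAT(0) spaces}, in Geometry of Riemann surfaces, Cambridge Univ. Press, 2010.

\bibitem[CG72]{CG} J. Carlson and P. Griffiths, \emph{A defect relation for equidimensional holomorphic mappings between algebraic varieties}, Ann. of Math. 95 (1972).

\bibitem[DH20]{DH} B. Deroin and S. Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

\bibitem[DKNP13]{DKNP} B. Deroin, V. Kleptsyn, A. Navas and K. Parwani, \emph{Symmetric random walks on $\mathrm{Homeo}^+(\mathbf R)$}, Ann. Probab. 41 (2013), 2066--2089.

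\bibitem[EH18]{EH} M. Ershov and S. He, \emph{On finiteness properties of the Johnson filtrations}, Duke Math. J. 167 (2018).

\bibitem[Far06]{Farb} B. Farb, \emph{Some problems on mapping class groups and moduli space}, Proc. Sympos. Pure Math. 74, 2006.

\bibitem[FM12]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[FSS26]{FSS} F. Fournier-Facio, R. Sauer and E. Schesler, \emph{Higher Brin--Thompson groups are Kazhdan}, arXiv:2610.09524.

\bibitem[GM88]{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[Hai95]{Hain} R. Hain, \emph{Torelli groups and geometry of moduli spaces of curves}, MSRI Publ. 28, 1995.

\bibitem[Har83]{Harer} J. Harer, \emph{The second homology group of the mapping class group of an orientable surface}, Invent. Math. 72 (1983).

\bibitem[HM98]{HM} J. Harris and I. Morrison, \emph{Moduli of curves}, Springer, 1998.

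\bibitem[Iva06]{Ivanov} N. Ivanov, \emph{Fifteen problems about the mapping class groups}, Proc. Sympos. Pure Math. 74, 2006.

\bibitem[JZ97]{JZ} J. Jost and K. Zuo, \emph{Harmonic maps of infinite energy and rigidity results for representations of fundamental groups of quasiprojective varieties}, J. Differential Geom. 47 (1997).

\bibitem[Kob84]{Kobayashi} R. Kobayashi, \emph{K\"ahler--Einstein metric on an open algebraic manifold}, Osaka J. Math. 21 (1984).

\bibitem[KS97]{KS} N. Korevaar and R. Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. 5 (1997).

\bibitem[LL23]{LL} A. Landesman and D. Litt, \emph{Applications of the algebraic geometry of the Putman--Wieland conjecture}, Proc. Lond. Math. Soc. 127 (2023).

\bibitem[Ner96]{Neretin} Yu. Neretin, \emph{Categories of symmetries and infinite-dimensional groups}, Oxford Univ. Press, 1996.

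\bibitem[Par21]{Parwani} K. Parwani, \emph{$C^1$ actions on the circle of finite index subgroups of $\Mod(\Sigma_g)$, $\mathrm{Aut}(F_n)$, and $\mathrm{Out}(F_n)$}, arXiv:2108.06814.

\bibitem[Put10]{Putman} A. Putman, \emph{A note on the abelianizations of finite-index subgroups of the mapping class group}, Proc. Amer. Math. Soc. 138 (2010).

\bibitem[PW13]{PW} A. Putman and B. Wieland, \emph{Abelian quotients of subgroups of the mapping class group and higher Prym representations}, J. Lond. Math. Soc. 88 (2013).

\bibitem[RW00]{RW} C. Rourke and B. Wiest, \emph{Order automatic mapping class groups}, Pacific J. Math. 194 (2000).

\bibitem[Sam86]{Sampson} J. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. 49, 1986.

\bibitem[Siu80]{Siu} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980).

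\bibitem[Wit94]{Witte} D. Witte, \emph{Arithmetic groups of higher $\mathbb Q$-rank cannot act on $1$-manifolds}, Proc. Amer. Math. Soc. 122 (1994).

\end{thebibliography}

\end{document}
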